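\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Th}{\widehat{\mathcal{T}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\til}[1]{\widetilde{#1}}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\rmax}{rmax}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal exhaustion functions on moduli spaces]{Double coverings and optimal exhaustion functions on the moduli spaces of pointed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
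We use double coverings of surfaces to study the convexity of the classifying spaces of mapping class groups. We first show that for $g\geq 2$ and $n\geq 1$, the moduli space of $n$-pointed Riemann surfaces of genus $g$ and even level $m\geq 4$ carries a smooth exhaustion function whose Levi form has at most $g-1$ non-positive eigenvalues. This number is optimal, and Harer's upper bound for the virtual cohomological dimension follows by Morse theory. We then extend Harer's bound to the homotopy type of every closed analytic subspace. Finally, we answer a question of Looijenga about the Dolbeault cohomology of moduli space, and we treat its partial compactifications.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $S$ be a closed, connected, oriented surface of genus $g\geq 2$, and let $n\geq 0$. We write $PMCG(S;n)$ for the pure mapping class group of $S$ with $n$ marked points, and $\M_{g,n}$ for the corresponding moduli space. For $m\geq 3$, the mapping classes that act trivially on $H_1(S;\Z/m)$ form a subgroup of finite index that acts freely on Teichm\"uller space. The quotient $\M_{g,n}[m]$ is an aspherical complex manifold of dimension $3g-3+n$. By a theorem of Harer~\cite{Harer}, the virtual cohomological dimension is given by:
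\begin{equation}\label{eq:harer}
\vcd(PMCG(S;n))=\dim_{\C}\M_{g,n}+
\begin{cases}
g-2 & \text{if $n=0$}\\
g-1 & \text{if $n\geq 1$.}
\end{cases}
\end{equation}
This formula underlies other estimates, such as the one that Gon\c{c}alves, Guaschi and Maldonado~\cite{GGM} obtain for non-orientable surfaces from the orientable double covering. Harer's proof is topological. The aim of this paper is to show that the upper bound in~(\ref{eq:harer}) comes from a convexity property of the complex structure.

Let $f$ be a smooth real function on a complex manifold. Its \emph{Levi form} is $\Lev f(\xi)=\sum f_{z_j\bar z_k}\xi_j\bar\xi_k$. We say that $f$ has \emph{index at most $q$} if at every point, $\Lev f$ is positive definite on a complex subspace of codimension at most $q$. The manifold is \emph{$q$-complete} if it has an exhaustion function of index at most $q$. With this convention, the $0$-complete manifolds are the Stein manifolds. By Morse theory, a $q$-complete manifold of dimension $d$ has the homotopy type of a complex of dimension at most $d+q$. So by~(\ref{eq:harer}), the following result is optimal.

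\begin{theorem}\label{th:main}
Let $g\geq 2$ and $n\geq 1$, and let $m\geq 4$ be even. Then $\M_{g,n}[m]$ is $(g-1)$-complete.
\end{theorem}

The motivation for such a statement is Looijenga's conjecture that $\M_g$ is a union of $g-1$ affine open sets~\cite{FL}, which was proved for $g\leq 5$ in~\cite{FoP}. The closest earlier work in arbitrary genus is that of Mondello~\cite{Mondello}. He constructed exhaustion functions of controlled index on the strata of Abelian differentials, but not on moduli space itself.

Unlike a bound on cohomological dimension of the fundamental group, Theorem~\ref{th:main} gives information about subvarieties that improves as their dimension decreases.

\begin{theorem}\label{th:homotopy}
Let $g\geq 2$ and $n\geq 0$, let $m\geq 4$ be even, and let $Z$ be a closed analytic subspace of $\M_{g,n}[m]$ of dimension $d$. Then $Z$ has the homotopy type of a CW-complex of dimension at most $d+g-1$, and at most $d+g-2$ if $n=0$.
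\end{theorem}

If $Z$ is the whole space, we recover the upper bound in~(\ref{eq:harer}), which is not used in the proof. If $Z$ is compact and $n=0$, we recover the inequality $d\leq g-2$ of Diaz~\cite{Diaz}. A cohomological statement of this kind for algebraic subvarieties was put forward in the preprint~\cite{L12}.

We then turn to sheaf cohomology. Looijenga asked whether the Dolbeault cohomological dimension of $\M_{g,n}$ is $g-2$ for $n=0$ and $g-1$ for $n\geq 1$ (see~\cite[Section~1.1]{Mondello}). The upper bounds proved in~\cite{Mondello} are $2g-2$ and $2g-1$ respectively. The first part of the next theorem answers this question. The second part is the analytic form of the vanishing predicted by Roth and Vakil~\cite{RV} for open subsets of the Deligne--Mumford compactification $\Mb_{g,n}$.

\begin{theorem}\label{th:dolbeault}
Let $g\geq 2$ and $n\geq 0$.
\begin{enumerate}[(a)]
\item The largest degree in which a coherent analytic sheaf on $\M_{g,n}$ can have non-zero cohomology is $g-2$ if $n=0$, and $g-1$ if $n\geq 1$.
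\item Let $O\subset\Mb_{g,n}$ be an open union of strata whose curves have at most $k$ components of geometric genus zero. Then $H^i(O,\mathcal F)=0$ for every coherent analytic sheaf $\mathcal F$ on $O$ and all $i>g-1+k$.
\end{enumerate}
\end{theorem}

Our results are complex analytic, and analytic and algebraic cohomological dimensions differ in general~\cite[Section~1.2]{Mondello}. We do not construct affine coverings or stratifications. For $n=0$ we obtain Theorems~\ref{th:homotopy} and~\ref{th:dolbeault}, but not an exhaustion function of index $g-2$.

The proof starts from an idea of Grushevsky and Krichever~\cite{GK}, who used differentials with real periods to foliate $\M_{g,2}$ by complex leaves of codimension $g$. We use anti-invariant differentials on an unramified double covering, which requires only one marked point and gives codimension $g-1$. Their energy is a function of index at most $g-1$. The computation of its Levi form is a version of the curvature formula for normal functions (see~\cite{Hain}). This function is not proper. We correct it near the boundary by induction, and we glue the local corrections by interlacing staircase functions. Each gluing costs one eigenvalue, and a count of genera shows that one eigenvalue is always available.

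In Section~\ref{sec:roots}, we describe the compactification on which the gluing takes place. In Section~\ref{sec:energy}, we study the energy functions of double coverings. Theorem~\ref{th:main} is proved in Section~\ref{sec:exhaustion}, and Theorems~\ref{th:homotopy} and~\ref{th:dolbeault} in Section~\ref{sec:cohomology}. The Appendix deals with the boundary points at which the induction stops.

\section{Roots of stable surfaces and tame functions}\label{sec:roots}

We fix a point $p\in S$ and an even integer $m\geq 4$. Let $\T$ be the Teichm\"uller space of $S\setminus\{p\}$, let $\Gamma$ be the subgroup of $PMCG(S;1)$ of level $m$, and let $U=\T/\Gamma=\M_{g,1}[m]$. Let $\Th$ be the augmented Teichm\"uller space of marked stable surfaces. The quotient $\Th/\Gamma$ is compact and metrisable, and maps continuously onto $\Mb_{g,1}$ (see~\cite{ACG}). The hyperbolic length $\ell_\gamma$ of a closed curve $\gamma$ is a continuous function from $\Th$ to $[0,\infty]$.

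Let $x\in\Th$. The \emph{root} $R$ of $x$ is the component containing $p$ of the complement of the pinched curves. We write $\partial R$ for the set of pinched curves adjacent to $R$. The other components of $S\setminus\partial R$ are the \emph{tails} of $x$, and they may contain further pinched curves. Let $h(x)$ be the sum of the genera of the tails.

We write $x\sim x'$ if $x$ and $x'$ have the same root, with the same marked hyperbolic structure. Let $Y$ be the quotient of $\Th$ by $\sim$ and $\Gamma$. It contains $U$ as a dense open subset, and $h$ is defined on $Y$. Up to the level structure, this is the compactification of Kontsevich and Looijenga~\cite{Ko,L95}. We only use its topology.

Choose primitive, non-peripheral closed curves $\gamma_1,\ldots,\gamma_k$ that fill $R\setminus\{p\}$, and $\varepsilon>0$. We call
\[
V=\{x'\in\Th \mid |\ell_{\gamma_i}(x')-\ell_{\gamma_i}(x)|<\varepsilon \text{ for all $i$}\}
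\]
a \emph{patch} around $x$. It is open and saturated for $\sim$, and the root of each of its points contains $R$. It is invariant under the group $\Gamma_R$ of those elements of $\Gamma$ that have a representative equal to the identity on $R$ away from a collar of $\partial R$.

\begin{lemma}\label{lem:patch}
The space $Y$ is compact and metrisable. Every point of $Y$ has a basis of neighbourhoods consisting of images of patches $V$ such that $f(V)\cap V=\varnothing$ for all $f\in\Gamma\setminus\Gamma_R$.
\end{lemma}

\begin{proof}
By passing to a covering, each point of a patch induces a complete hyperbolic structure on $R\setminus\{p\}$ whose ends are cusps or funnels. Such a structure is determined by the lengths of the non-peripheral curves, and a bound on the lengths of a filling family confines it to a compact set. So there are patches $V_1\supset V_2\supset\cdots$ around $x$ on which these structures converge uniformly to that of $x$. Choose patches $V'_j$ in the same way around a point $x'$ with root $R'$.

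Suppose that for infinitely many $j$, there is $f_j\in\Gamma$ such that $f_j(V_j)$ meets $V'_j$. At a common point, the curves of $f_j(\partial R)$ and $\partial R'$ are arbitrarily short, whereas the non-peripheral curves of $f_j(R)$ and $R'$ have lengths bounded below. By the collar lemma, $f_j(R)=R'$ for large $j$. The mapping class group of $R$ acts properly discontinuously on the structures above, so $f_j(x)\sim x'$ for large $j$. It follows that the compact space $Y$ is Hausdorff, hence metrisable, and that the images of the $V_j$ form a basis of neighbourhoods.

If $x'=x$, then $f_j$ induces a mapping class of $R$ of finite order. An element of level $m\geq 3$ that preserves a multicurve preserves each curve and each complementary component, and induces on each component a class that is trivial or of infinite order~\cite[Chapter~1]{Ivanov}. Thus $f_j\in\Gamma_R$.
\end{proof}

From now on, all patches are taken from such a sequence $V_j$, with $j$ large. A $\Gamma_R$-invariant function on $V\cap\T$ is then a function on the part of $U$ lying in the image of $V$. If a sequence in $U$ converges in $Y$ to the image of $x$, then a subsequence lifts to a sequence in $V$ that converges to a point equivalent to $x$. We may choose the markings so that the metrics agree near the cusp $p$ and converge smoothly on compact subsets of $R\setminus\{p\}$.

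Let $x'\in V$ have root $R'$. The components of $R'\setminus\partial R$ other than $R$ will be called the \emph{pieces} of $x'$. Let $\mathcal G$ be the graph whose vertices are the pieces and the tails of $x'$, and whose edges are the curves of $\partial R'\setminus\partial R$. Its components correspond to the tails of $x$, so:
\begin{equation}\label{eq:genus}
h(x)=h(x')+b_1(\mathcal G)+\sum_{\text{pieces }P}g(P).
\end{equation}
In particular, $h$ is upper semi-continuous on $Y$.

At a point of $\T$, write $S\setminus\{p\}=\mathbb H/G$, where the cusp is at $\infty$ and its stabiliser is generated by $\sigma\mapsto\sigma+1$. Then $z=e^{2\pi i\sigma}$ is a coordinate at $p$, and $D=\{|z|<e^{-2\pi}\}$ is an embedded disc that is disjoint from the standard collars of simple closed geodesics. For a tangent vector $v$ at $p$, set $\|v\|=|dz(v)|$. If $v\neq 0$ varies holomorphically over an open subset of $\T$, we define:
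\begin{equation}\label{eq:omega}
\omega=\frac1\pi\Lev\log\|v\|.
\end{equation}
By a theorem of Wolpert~\cite[Theorem~5 and Corollary~6]{W1}, $\omega$ is a positive multiple of the Takhtajan--Zograf metric. In other words, for a harmonic Beltrami differential $\mu$,
\[
\omega(\mu)=c\int|\mu|^2E\,dA,\quad\text{where } E(\sigma)=\sum_{A\in G_\infty\backslash G}(\im A\sigma)^2
\]
and $c>0$ is a constant.

A continuous function $\chi$ on $Y$ is \emph{tame} if it is smooth on $U$ and satisfies $|\Lev\chi|\leq C\omega$ and $|\partial\chi|^2\leq C\omega$ for some constant $C$. Sums and products of tame functions are tame.

\begin{lemma}\label{lem:tame}
Let $W$ be a neighbourhood of a point $y\in Y$. There is a tame function $\chi\colon Y\to[0,1]$ with support in $W$ that is equal to $1$ near $y$.
\end{lemma}

\begin{proof}
For a simple closed geodesic $\gamma$ with a lift $\til\gamma$ to $\mathbb H$, Wolpert~\cite[Section~1.2]{W2} proved that:
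\begin{equation}\label{eq:wolpert}
2|\partial\ell_\gamma|^2\leq\ell_\gamma\Lev\ell_\gamma
\quad\text{and}\quad
\Lev\ell_\gamma(\mu)\leq C\int|\mu|^2P_\gamma\,dA,
\end{equation}
where $C$ is universal and $P_\gamma(\sigma)=\sum_{A\in\langle\gamma\rangle\backslash G}e^{-2d(A\sigma,\til\gamma)}$. These inequalities hold for every primitive closed geodesic. Indeed, such a geodesic lifts to a simple one in a finite covering~\cite{Scott}, and the integral unfolds to an integral over $\mathbb H/\langle\gamma\rangle$.

Let $\gamma$ be one of the curves that define a patch. On this patch, $\gamma$ has bounded length, and it has a lift within a bounded distance of $i\in\mathbb H$. Hence $P_\gamma(\sigma)\leq C\sum_{A\in G}e^{-2d(A\sigma,i)}$. Since $e^{-d(\sigma,i)}\leq 2\im\sigma/(1+(\re\sigma)^2)$, summing first over $G_\infty$ gives $P_\gamma\leq CE$. So $\Lev\ell_\gamma$ and $|\partial\ell_\gamma|^2$ are bounded by a multiple of $\omega$ on the patch.

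By Lemma~\ref{lem:patch}, there is a patch around a representative of $y$ whose image has closure in $W$ and in the image of a larger patch. We take $\chi$ to be a smooth cut-off function of the lengths that define the smaller patch, extended by zero.
\end{proof}

We shall also use a regularised maximum, as in the gluing method of Richberg~\cite{Richberg}. This is a smooth convex function $\rmax(a,b)\geq\max(a,b)$ whose two partial derivatives are non-negative with sum $1$, and which equals $\max(a,b)$ if $|a-b|\geq 1/2$. At each point, the Levi form of $\rmax(f_1,f_2)$ is bounded below by a convex combination of $\Lev f_1$ and $\Lev f_2$.

\section{Double coverings and energy functions}\label{sec:energy}

We treat two situations simultaneously.
\begin{enumerate}[(i)]
\item In the \emph{local case}, $x\in\Th$ is a point with root $R$ and with $h=h(x)\geq 1$, and $V$ is a patch around $x$.
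\item In the \emph{global case}, $R$ is a small disc around $p$, and $\partial R$ consists of its boundary. There is a single tail, and we set $h=g$, $V=\Th$ and $\Gamma_R=\Gamma$.
\end{enumerate}
Pieces are defined in the same way in both cases, and~(\ref{eq:genus}) holds with $h$ on the left-hand side.

Choose a tail $T$ of positive genus, and a curve $e\in\partial R$ adjacent to $T$. Intersection modulo $2$ with a non-separating simple closed curve of $T$ defines a connected double covering $\til S\to S$ that is trivial outside $T$. Let $\iota$ be its involution, let $p^\pm$ be the points over $p$, and let $R^+$ be the sheet over $R$ that contains $p^+$. As $m$ is even, every element of $\Gamma_R$ has a lift that fixes $p^+$.

A point $x'\in V$ with root $R'$ is \emph{admissible} if $e\notin\partial R'$ and the covering is non-trivial over the piece adjacent to $e$. The admissible points form an open set that contains $V\cap\T$, and we use the same term for their images in $Y$. For a piece $P$, fill in the punctures of its inverse image $\til P$, and let $2q(P)$ be the dimension of the anti-invariant part of the first real homology group of the resulting closed surface. Set $q(x')=\sum_Pq(P)$. If $x'\in\T$, then the pieces are the original tails, and $q(x')=h-1$.

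\begin{lemma}\label{lem:count}
If $x'$ is admissible, then $q(x')+h(x')\leq h-1$.
\end{lemma}

\begin{proof}
Let $\mathcal G_0\subset\mathcal G$ be the subgraph formed by the curves over which the covering is non-trivial, and let $r_v$ be the valence in $\mathcal G_0$ of a vertex $v$. The covering is trivial over $\partial R$, so each $r_v$ is even. If the covering is trivial over $P$, then $q(P)=g(P)$. Otherwise $q(P)=g(P)+r_P/2-1$ by the Riemann--Hurwitz formula. By~(\ref{eq:genus}), it suffices to show that
\[
\sum_P(r_P/2-1)\leq b_1(\mathcal G)-1,
\]
where the sum is over the pieces of the second kind. There is at least one such piece, so the inequality holds if $\mathcal G_0$ has no edges. If it has an edge, the sum is at most $\sum_{r_v\geq 2}(r_v/2-1)$. This is minus the Euler characteristic of the union of the edges of $\mathcal G_0$, and so is at most $b_1(\mathcal G)-1$.
\end{proof}

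Let $H$ and $H^\circ$ be the anti-invariant parts of $H_1(\til S;\R)$ and $H_1(\til S\setminus\{p^\pm\};\R)$ respectively. Then $H$ is symplectic of dimension $2g-2$, and it is the quotient of $H^\circ$ by the class of a loop around $p^+$. Consider the curves of $\partial R\setminus\{e\}$, together with a maximal family of disjoint simple closed curves in $R\setminus\{p\}$ whose union does not separate $R$. Let $I\subset H^\circ$ be spanned by the classes $c^+-\iota c^+$, where $c^+$ runs over the lifts of all of these curves to the closure of $R^+$.

Take a loop that leaves $p$, avoids these curves, crosses $e$, follows a loop in $T$ over which the covering is non-trivial, and returns the same way. It lifts to a path $c_0$ from $p^-$ to $p^+$. We identify $H$ with the subspace of $H^\circ$ of classes whose intersection number with $c_0$ is zero. Then $I$ is an isotropic subspace of $H$. We shall use the following standard fact twice.
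\begin{itemize}
\item[$(*)$] If $K$ is the span of a multicurve in the first homology of a closed oriented surface, then $K^\perp/K$ is the direct sum of the first homology groups of the complementary components, with their punctures filled in.
\end{itemize}
Apply this to the inverse image of $\partial R$, and take anti-invariant parts. The class defined by $e$ is a combination of those defined by the other curves of $\partial R$, and the remaining generators of $I$ span a Lagrangian in the summand that comes from $R$. So $I^\perp/I$ is the sum of the contributions of the tails, and has dimension $2(h-1)$. Thus $\dim I=g-h$.

Fix a point of $\T$. Consider the smooth, closed, anti-invariant real $1$-forms $\eta$ on $\til S\setminus\{p^\pm\}$ whose periods on $I$ vanish, and such that $\eta\mp d\arg z/2\pi$ is smooth at $p^\pm$. We define:
\[
\mathcal E(\eta)=\lim_{\varepsilon\to0}\Bigl(\int_{\til S_\varepsilon}\eta\wedge*\eta+\frac1\pi\log\varepsilon\Bigr)
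\quad\text{and}\quad u=\min_\eta\mathcal E(\eta),
\]
where $\til S_\varepsilon$ is the complement of the two discs $|z|<\varepsilon$. The function $u$ is $\Gamma_R$-invariant. The energy of $\eta$ in the two discs over $D$ is at least that of $d\arg z/2\pi$, so:
\begin{equation}\label{eq:outside}
0\leq\int_{\til S\setminus\til D}\eta\wedge*\eta\leq\mathcal E(\eta)+2.
\end{equation}
In particular, $u\geq-2$. Recall also that the energy of a closed form on an annulus is at least the modulus times the square of the period.

\begin{lemma}\label{lem:proper}
The function $u$ tends to $+\infty$ at every point of the image of $V$ that is not admissible.
\end{lemma}

\begin{proof}
Suppose that $u$ is bounded along a sequence that converges to a point with root $R'$, and consider the minimising forms. The moduli of the collars of $\partial R'$ tend to infinity. So by~(\ref{eq:outside}), the periods along the lifts of the curves of $\partial R'$ tend to zero. The periods along the lifts of the curves of $\partial R\setminus\{e\}$ vanish. By Stokes' theorem on $R^+$, the period along $e^+$ is $\pm1$, hence $e\notin\partial R'$. If the covering were trivial over the piece adjacent to $e$, then Stokes' theorem on the sheet adjacent to $e^+$ would show that this period tends to zero. So the limit is admissible.
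\end{proof}

To compute the Levi form of $u$, we need some identities. Let $\tau$ be a holomorphic family of symmetric $r\times r$ matrices with $B=\im\tau$ positive definite, and let $\nu$ be a holomorphic map to $\C^r$. For $a\in\C^r$ and a tangent vector $\xi$ of type $(1,0)$, set:
\[
|a|_B^2=a^*B^{-1}a\quad\text{and}\quad A_\nu(\xi)=\xi\nu-(\xi\tau)B^{-1}\im\nu.
\]
Note that $A_\nu$ is real linear in $\nu$.

\begin{lemma}\label{lem:siegel}\mbox{}
\begin{enumerate}[(a)]
\item We have $\partial(B^{-1}\im\nu)=\frac1{2i}B^{-1}A_\nu$ and $\Lev|\im\nu|_B^2=\frac12|A_\nu|_B^2$.
\item The function $N=|\nu|_B^2$ satisfies $|A_\nu|_B^2\leq 2\Lev N$ and $|\partial N|^2\leq N\Lev N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries of $B$ and $\im\nu$ are pluriharmonic, $\partial B=\partial\tau/2i$, and $\partial\im\nu=\partial\nu/2i$. Part~(a) follows by differentiation. For~(b), let $a=\partial\nu-(\partial B)B^{-1}\nu$ and $b=(\partial B)B^{-1}\bar\nu$. Differentiation gives $\partial N=\nu^*B^{-1}a$ and $\Lev N=|a|_B^2+|b|_B^2$. Moreover $A_\nu=a+b$.
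\end{proof}

\begin{proposition}\label{prop:levi}\mbox{}
\begin{enumerate}[(a)]
\item The function $u$ is smooth, and at each point, $\Lev u=\omega$ on a subspace of codimension at most $h-1$.
\item Let $x'\in V\setminus\T$ be admissible, with root $R'$. There exist a patch $V'\subset V$ around $x'$, a constant $C$, and a bounded, smooth, $\Gamma_{R'}$-invariant function $w>0$ on $V'\cap\T$ with the following properties:
\begin{enumerate}[(i)]
\item $|\partial w|^2\leq w\Lev w$;
\item at each point, $\Lev u\geq\omega-C\Lev w$ on a subspace of codimension at most $q(x')$;
\item $w$ tends to $0$ at the image in $Y$ of every point of $V'$ with root $R'$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $r=h-1$. Choose a symplectic basis $(a_j,b_j)_{1\leq j\leq g-1}$ of $H$ such that $I$ is spanned by the $a_j$ with $j>r$. Let $\vartheta_1,\ldots,\vartheta_{g-1}$ be the anti-invariant holomorphic forms dual to the $a_j$. Let $\vartheta_0$ be the anti-invariant form with simple poles at $p^\pm$, residues $\pm1/2\pi i$, and zero $a$-periods. The periods
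\[
\tau_{jk}=\int_{b_k}\vartheta_j\quad\text{and}\quad\zeta_j=\int_{b_j}\vartheta_0=\pm\int_{c_0}\vartheta_j
\]
are holomorphic on $\T$, the last equality being the reciprocity law. By Dirichlet's principle, it suffices to minimise $\mathcal E$ over the forms $\eta=\re(\vartheta_0+\sum t_j\vartheta_j)$, where $t_j\in\C$ and $\re t_j=0$ for $j>r$. The Riemann bilinear relations give:
\[
\mathcal E(\eta)=\mathcal E(\re\vartheta_0)+2\sum_j\re t_j\,\im\zeta_j+\sum_{j,k}t_j\bar t_k\im\tau_{jk}.
\]
They also identify the energy of $\re\vartheta_0$ on $\til S_\varepsilon$, up to sign and $o(1)$, with the imaginary part of the integral of $\vartheta_0$ along $c_0\cap\til S_\varepsilon$. If we truncate using a coordinate $z'$ that depends holomorphically on the point of $\T$, then the renormalised integral is locally holomorphic. Since $|z/z'|$ tends to $\|\partial/\partial z'\|$ at $p$, it follows that $\mathcal E(\re\vartheta_0)-\frac1\pi\log\|\partial/\partial z'\|$ is pluriharmonic. By~(\ref{eq:omega}), the Levi form of $\mathcal E(\re\vartheta_0)$ is $\omega$.

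From now on, let $\tau=(\tau_{jk})_{j,k\leq r}$, $\zeta=(\zeta_j)_{j\leq r}$ and $B=\im\tau$. The minimum is attained at $t=-B^{-1}\im\zeta\in\R^r$, the other $t_j$ being zero. So $u=\mathcal E(\re\vartheta_0)-|\im\zeta|_B^2$, and by Lemma~\ref{lem:siegel}(a):
\begin{equation}\label{eq:leviu}
\Lev u=\omega-\tfrac12|A_\zeta|_B^2.
\end{equation}
The kernel of $A_\zeta$ has codimension at most $r$, which proves~(a).

(b) As $x'$ is admissible, we may choose $c_0$ in the inverse image $\til R'$ of $R'$. Let $l=r-q(x')$. For $l<j\leq r$, we choose the $a_j,b_j$ to be anti-invariant cycles over the pieces that form symplectic bases of the spaces defining the numbers $q(P)$. These classes are orthogonal to $I$, so they are part of a basis as in~(a).

There is a form $\eta$ dual to $c_0$ that competes in the definition of $u$ and whose support is relatively compact in $\til R'$. Hence $u$ is bounded on a small patch $V'$. For $l<j\leq r$, the number $t_j$ is the period of the minimising form along the fixed cycle $a_j$ of $\til R'$. By~(\ref{eq:outside}), these numbers are bounded on $V'$ too.

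Let $\tau'$ and $B'$ be the upper left $l\times l$ blocks of $\tau$ and $B$. Define $\nu_0=(\zeta_i)_{i\leq l}$, and $\nu_j=(\tau_{ij})_{i\leq l}$ for $l<j\leq r$. We set:
\[
w=|\nu_0|_{B'}^2+\sum_{l<j\leq r}|\nu_j|_{B'}^2+\sum_{c\in\partial R'}\ell_c.
\]
Each term satisfies the inequality in~(i), by Lemma~\ref{lem:siegel}(b) and~(\ref{eq:wolpert}). The Cauchy--Schwarz inequality then gives~(i) for the sum.

To prove~(ii), we restrict to the subspace on which $\partial t_j=0$ for $l<j\leq r$. Its codimension is at most $q(x')$. On this subspace, the last $q(x')$ coordinates of $B^{-1}A_\zeta$ vanish by Lemma~\ref{lem:siegel}(a). So $|A_\zeta|_B=|A'|_{B'}$, where $A'$ consists of the first $l$ coordinates of $A_\zeta=\partial\zeta+(\partial\tau)t$. The first $l$ equations of the system $Bt=-\im\zeta$ show that:
\[
A'=A_{\nu_0}+\sum_{l<j\leq r}t_jA_{\nu_j},
\]
where the terms on the right are formed with respect to $\tau'$. Lemma~\ref{lem:siegel}(b) now gives $\frac12|A_\zeta|_B^2\leq(1+\sum_{j>l}t_j^2)\Lev w$ on our subspace, and~(ii) follows from~(\ref{eq:leviu}).

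Finally, let $J$ be the span of the $a_j$ with $j>l$, so that $I\subset J$. The forms $\vartheta_1,\ldots,\vartheta_l$ are a basis of the space of anti-invariant holomorphic forms with zero periods on $J$, and $B'$ is their Gram matrix for the $L^2$ norm. Thus $|\nu_0|_{B'}$ and $|\nu_j|_{B'}$ are the norms of integration along $c_0$ and $b_j$ on this space. These chains, and cycles that generate $J$, lie in $\til R'$. Hence $w$ is $\Gamma_{R'}$-invariant.

Consider a sequence that converges to a point with root $R'$, and a form of norm one in the above space at each of its points. A subsequence of these forms converges on compact subsets of $\til R'$. The limit is square integrable, so it extends holomorphically across the punctures. It is anti-invariant, and its periods on $J$ vanish. By~$(*)$, applied to the filled-in surface $\til R'$ and the lifts of $\partial R\setminus\partial R'$, the generators of $J$ span a Lagrangian of its anti-invariant homology. The limit is therefore zero, and the integrals along $c_0$ and the $b_j$ tend to zero. This proves~(iii). It also shows that $w$ is bounded after shrinking $V'$.
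\end{proof}

A bounded perturbation removes the error term in Proposition~\ref{prop:levi}(b).

\begin{proposition}\label{prop:ustar}
There is a smooth function $\rho\colon U\to[0,1]$ such that $u^*=u+\rho$ has the following property. Every admissible point $y\in Y$ has a neighbourhood $W$ such that at each point of $W\cap U$, we have $\Lev u^*\geq\omega/2$ on a subspace of codimension at most $q(y)$.
\end{proposition}

\begin{proof}
Let $x'$, $V'$ and $w$ be as in Proposition~\ref{prop:levi}(b). Property~(i) implies that $\Lev w^{1/2}\geq\frac14w^{-1/2}\Lev w\geq0$. Let $\chi\colon Y\to[0,1]$ be tame, supported in the image of $V'$, and equal to $1$ on an open neighbourhood $W'$ of the image of $x'$. For $K\geq\sup w^{1/2}+2$, the function
\[
\rho'=\rmax\bigl(w^{1/2}+1+K(\chi-1),\,0\bigr)
\]
extends by zero to a bounded smooth function on $U$. Its Levi form is bounded below by a constant multiple of $\omega$, and $\rho'=w^{1/2}+1$ on $W'\cap U$.

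There are countably many possible roots $R'$. For each of them, countably many sets $W'$ associated with that root cover the admissible points with root $R'$. Enumerate all of the resulting data as $(W_j,w_j,\rho_j)$. Choose $\varepsilon_j>0$ so small that $\rho=\sum\varepsilon_j\rho_j$ converges with all derivatives on compact sets, that $\rho\leq1$, and that the sum of the lower bounds for the Levi forms is at least $-\omega/2$. Then $\Lev\rho\geq-\omega/2$ on $U$, and
\[
\Lev\rho\geq\tfrac14\varepsilon_jw_j^{-1/2}\Lev w_j-\omega/2\quad\text{on $W_j\cap U$.}
\]
If $y\in U$, we apply Proposition~\ref{prop:levi}(a). Otherwise $y\in W_j$ for some $j$ associated with the root of $y$. Then $w_j^{-1/2}$ tends to infinity at $y$, and we apply Proposition~\ref{prop:levi}(b)(ii).
\end{proof}

\section{Exhaustion functions}\label{sec:exhaustion}

By Proposition~\ref{prop:rational} in the Appendix, there is a smooth function $\varphi\geq1$ on $U$ such that $\Lev\varphi\geq-2\pi\omega$, and which tends to $+\infty$ at every point of $Y\setminus U$ where $h=0$. The remaining boundary points will be treated by induction. Before proving Theorem~\ref{th:main}, we establish two results. The first one makes the local functions given by the induction compatible.

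\begin{lemma}\label{lem:stairs}
Let $Q_i\subset K_i$, $i=1,2,\ldots$, be a finite or infinite sequence of pairs of compact subsets of $Y$, with $h=0$ on $Q_i$. Let $\Phi_i$ be a continuous function on $K_i\cap U$ that tends to $+\infty$ at each point of $K_i\setminus U$. Then there are smooth, non-decreasing, unbounded functions $\kappa_i\colon\R\to[0,\infty)$ such that, with $G_i=\kappa_i\circ\Phi_i$:
\begin{enumerate}[(a)]
\item $G_i\leq\varphi-1$ on $Q_i\cap U$;
\item $|G_i-G_j|\leq i+j$ on $K_i\cap K_j\cap U$;
\item the sets $K_i\cap\Phi_i^{-1}(\operatorname{supp}\kappa_i')$ are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose numbers $c_{k,i}$, for $k\geq i$, in the lexicographic order of the pairs $(k,i)$. If $k>i$, we require that $c_{k,i}>c_{k-1,i}+1$. We also require that $c_{k,i}$ exceed all values of $\Phi_i$ on the sets
\[
Q_i\cap\{\varphi\leq k+1\}\quad\text{and}\quad K_i\cap K_j\cap\{\Phi_j\leq c_{l,j}+1\},
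\]
where $(l,j)$ runs over the earlier pairs. This is possible because these are finitely many compact subsets of $U$. Let $\kappa_i$ start at $0$, increase by $1$ on each interval $[c_{k,i},c_{k,i}+1]$, and be locally constant elsewhere. Then~(c) holds by construction.

At a point where $G_i>0$, let $k$ be maximal such that $\Phi_i\geq c_{k,i}$. Then $G_i\leq k$. If the point lies in $Q_i$, then $\varphi>k+1$, which gives~(a). If it lies in $K_j$, then $\Phi_j>c_{l,j}+1$ for $j\leq l<k$, so $G_j\geq k-j$. This gives~(b).
\end{proof}

\begin{proposition}\label{prop:induction}
Consider either of the two cases of Section~\ref{sec:energy}. Let $\Omega$ be an open subset of $Y$ whose closure lies in the image of $V$. Then there is a smooth function $F$ on $\Omega\cap U$ of index at most $h-1$ that tends to $+\infty$ at every point of $\Omega\setminus U$.
\end{proposition}

\begin{proof}
We argue by induction on $h$. Let $Y_0$ be the set of admissible points of $\overline\Omega$, which is locally compact. By Lemma~\ref{lem:proper}, each set $\{u^*\leq c\}\cap\Omega$ is relatively compact in $Y_0$. Let $Y_1$ be the closed subset of $Y_0$ of points $y$ with $h(y)\geq1$. By Lemma~\ref{lem:count}, $h(y)\leq h-1$ for all $y\in Y_1$. In particular, $Y_1$ is empty if $h=1$.

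By the induction hypothesis and Proposition~\ref{prop:ustar}, each $y\in Y_1$ has an open neighbourhood $W_y$ in $Y$, consisting of admissible points, with two properties:
\begin{itemize}
\item there is a smooth function $\Phi_y$ on $W_y\cap U$ of index at most $h(y)-1$ that tends to $+\infty$ at each point of $W_y\setminus U$;
\item at each point of $W_y\cap U$, we have $\Lev u^*\geq\omega/2$ on a subspace of codimension at most $q(y)$.
\end{itemize}
Using Lemma~\ref{lem:tame} and a compact exhaustion of $Y_0$, choose points $y_i\in Y_1$ and tame functions $\beta_i\colon Y\to[0,1]$ with supports $K_i\subset W_{y_i}$. We do this so that each compact subset of $Y_0$ meets only finitely many $K_i$, and so that the union $N$ of the interiors of the sets $\{\beta_i=1\}$ contains $Y_1$. The functions $\chi_i=\beta_i\prod_{j<i}(1-\beta_j)$ are tame. Their sum is at most $1$, and is equal to $1$ on $N$.

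We apply Lemma~\ref{lem:stairs} with $\Phi_i=\Phi_{y_i}$ and $Q_i=(K_i\cap\overline\Omega)\setminus N$, and we define the following smooth functions on $\Omega\cap U$:
\[
G=\sum_i\chi_iG_i\quad\text{and}\quad\Psi=\rmax(\varphi,G).
\]
We claim that for each compact subset $K$ of $Y_0$, there is a constant $C_K$ such that at each point of $K\cap\Omega\cap U$, the inequalities
\begin{equation}\label{eq:claim}
\Lev u^*\geq\omega/2\quad\text{and}\quad\Lev\Psi\geq-C_K\,\omega
\end{equation}
hold on a common subspace of codimension at most $h-1$.

First suppose that the point is not in $N$. Then $G\leq\varphi-1$ there by Lemma~\ref{lem:stairs}(a), so $\Psi=\varphi$ nearby. The second inequality thus holds on the whole tangent space. The first is given by Proposition~\ref{prop:ustar}, because $q=h-1$ on $U$.

Now suppose that the point is in $N$. By Lemma~\ref{lem:stairs}(c), among the indices $j$ such that $K_j$ contains the point, we may choose one, say $i$, such that all of the other $G_j$ are constant nearby. Since $\sum\Lev\chi_j=0$ on $N$, on the kernel of $\partial\Phi_i$ we have:
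\begin{equation}\label{eq:leviG}
\Lev G=\chi_i\,\kappa_i'(\Phi_i)\Lev\Phi_i+\sum_j(G_j-G_i)\Lev\chi_j.
\end{equation}
Only finitely many indices occur over $K$. So by Lemma~\ref{lem:stairs}(b) and tameness, the last sum is bounded below by a fixed multiple of $\omega$. We intersect the kernel of $\partial\Phi_i$ with the two subspaces provided by the properties of $W_{y_i}$. On the intersection, the first term of~(\ref{eq:leviG}) is non-negative, so~(\ref{eq:claim}) holds. By Lemma~\ref{lem:count}, its codimension is at most
\[
1+(h(y_i)-1)+q(y_i)\leq h-1.
\]
This proves the claim.

Let $\Lambda$ be a smooth, convex, increasing function such that $\Lambda'(c)>2C_K$ for all $c\geq-2$, where $K$ is the closure of $\{u^*\leq\lceil c\rceil\}\cap\Omega$. Set $F=\Lambda\circ u^*+\Psi$. By~(\ref{eq:claim}), $F$ has index at most $h-1$. Both of its terms are bounded below. At a non-admissible point of $\Omega$, the function $u^*$ tends to $+\infty$. At an admissible point of $\Omega\setminus U$, the function $G$ tends to $+\infty$ if the point is in $Y_1$, and $\varphi$ does so otherwise. Hence $F$ tends to $+\infty$ at every point of $\Omega\setminus U$.
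\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $n=1$, we apply Proposition~\ref{prop:induction} in the global case with $\Omega=Y$. Since $Y$ is compact, $F$ is an exhaustion function on $U$, and its index is at most $g-1$.

Let $n\geq2$, and let $\pi\colon W\to U$ be the $(n-1)$-fold fibre product of the universal curve. Then $\M_{g,n}[m]$ is the complement in $W$ of the divisors $\{x_i=p\}$ and $\{x_i=x_j\}$. If we give the former a large multiplicity, their sum $\Delta$ is ample on the fibres of $\pi$. Using a partition of unity on $U$, choose a Hermitian metric on $\mathcal O(\Delta)$ whose curvature is positive on the fibres. Let $f=-\log\|s\|$, where $s$ is the canonical section. Then $f$ tends to $+\infty$ along $\Delta$, and $\Lev f$ extends to a smooth form on $W$ that is positive on the fibres. As $\pi$ is proper, $\Lambda\circ F\circ\pi+f$ is an exhaustion function if $\Lambda$ is convex and increases rapidly enough. For such a $\Lambda$, its Levi form is also positive definite on the inverse images of suitable subspaces of codimension at most $g-1$ on which $\Lev F$ is positive definite.
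\end{proof}

\section{Homotopical and cohomological consequences}\label{sec:cohomology}

The notion of $q$-completeness extends to complex spaces by means of local embeddings, and it passes to closed analytic subspaces. We use three classical results.
\begin{itemize}
\item A $q$-complete space of dimension $d$ has the homotopy type of a CW-complex of dimension at most $d+q$~\cite{Hamm}.
\item On a $q$-complete space, coherent analytic sheaves have no cohomology in degrees greater than $q$~\cite{AG}.
\item A $q$-complete closed analytic subspace of a complex space has a basis of $q$-complete neighbourhoods~\cite[Theorem~1]{Demailly}.
\end{itemize}
Let $\pi\colon\M_{g,1}[m]\to\M_g[m]$ denote the universal curve.

\begin{proof}[Proof of Theorem~\ref{th:homotopy}]
If $n\geq1$, the result follows from Theorem~\ref{th:main} and~\cite{Hamm}. So let $n=0$, and assume that $Z$ is connected. Let $c$ be the largest integer such that $H^c(Z;A)\neq0$ for some local system $A$ of Abelian groups. The Serre spectral sequence of the oriented surface bundle $\pi^{-1}(Z)\to Z$ gives $H^{c+2}(\pi^{-1}(Z);A)\cong H^c(Z;A)$. By the case $n=1$, we have $c+2\leq(d+1)+(g-1)$, so $c\leq d+g-2$.

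If $d+g-2\geq3$, this vanishing for all local systems implies the statement, by Wall's theorem~\cite[Theorem~E]{Wall}. If $d\leq g-2$, the real dimension of $Z$ is already at most $d+g-2$. In the remaining cases $g=2$, and then $\M_2[m]$ is affine, so $Z$ is Stein.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dolbeault}]
The cohomology of a coherent sheaf on the quotient of a complex space by a finite group is a direct summand of that of its pull-back. So we may prove the vanishing statements on finite Galois coverings, possibly ramified.

(a) For $n\geq1$, the upper bound follows from Theorem~\ref{th:main} and~\cite{AG}. For $n=0$, let $c$ be the largest degree in which a coherent sheaf $\mathcal F$ on $\M_g[m]$ has cohomology. Let $\mathcal F'=\pi^*\mathcal F\otimes\Omega^1_\pi$. Its direct images are coherent, and $R^1\pi_*\mathcal F'\cong\mathcal F$. The Leray spectral sequence gives $H^{c+1}(\M_{g,1}[m],\mathcal F')\cong H^c(\M_g[m],\mathcal F)$, so $c\leq g-2$.

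The lower bounds are known. By~\cite{FuP,BBP}, some smooth finite covering of $\M_{g,n}$ has non-zero complex cohomology in the degree given by~(\ref{eq:harer}). By the Fr\"olicher spectral sequence, one of its sheaves $\Omega^j$ has cohomology in a degree at least $g-2$ if $n=0$, and at least $g-1$ if $n\geq1$. We then take the direct image of this sheaf.

(b) Let $X$ be the normalisation of $\Mb_{g,n}$ in the covering defined by the action on the homology modulo $4$ of the punctured surface. We replace $O$ by its inverse image in $X$, and we argue by induction on the number of strata of $O$. The open stratum is covered by~(a).

Let $Z$ be a stratum of $O$ of maximal codimension $c\geq1$, so that $Z$ is closed in $O$. Its curves have $c$ nodes, and their components have genera $g_v$ and $n_v\geq1$ special points. By the result of~\cite{Ivanov} recalled in Lemma~\ref{lem:patch}, the monodromy of $Z$ preserves each component and each branch of each node. It acts trivially on the homology modulo $4$ of each closed normalised component. Thus $Z$ is a finite unramified covering of $\prod_v\M_{g_v,n_v}[4]$. The factors with $g_v\leq1$ are affine. Adding exhaustion functions of the factors, we see from Theorem~\ref{th:main} that $Z$ is $q$-complete for $q=\sum_v\max(g_v-1,0)$. Since $\sum_v(g_v-1)+c=g-1$, we have:
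\begin{equation}\label{eq:strata}
q+c\leq g-1+k.
\end{equation}

On a small neighbourhood $N$ of $Z$ in $O$, the smoothing parameters of the nodes define $c$ Cartier divisors whose intersection is $Z$ as a set. By~\cite{Demailly}, we may assume that $N$ is $q$-complete. The complement in $N$ of any union of these divisors is $q$-complete too: it suffices to add $-\log\|s\|$, for a defining section $s$, to a rapidly increasing convex function of the exhaustion function. So $N\setminus Z$ is a union of $c$ open sets all of whose intersections are $q$-complete, and $H^i(N\setminus Z,\mathcal F)=0$ for $i>q+c-1$. The result now follows from~(\ref{eq:strata}), the induction hypothesis and the exact sequence
\[
H^{i-1}(N\setminus Z,\mathcal F)\longrightarrow H^i(O,\mathcal F)\longrightarrow H^i(O\setminus Z,\mathcal F)\oplus H^i(N,\mathcal F).\qedhere
\]
\end{proof}

\appendix
\section*{Appendix}
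\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

We construct the function $\varphi$ of Section~\ref{sec:exhaustion} from theta divisors. Let $\psi$ be the cotangent line at $p$, and let $\lambda$ be the Hodge line bundle on $\Mb_{g,1}$. We equip $\psi$ over $\M_{g,1}$ with the norm dual to that of Section~\ref{sec:roots}.

\begin{proposition}\label{prop:rational}
There is a smooth function $\varphi\geq1$ on $U$ such that $\Lev\varphi\geq-2\pi\omega$, and which tends to $+\infty$ at every point of $Y\setminus U$ where $h=0$.
\end{proposition}

\begin{proof}
Let $(C,p)$ be a singular stable curve with $h=0$, so that its tails are trees of rational curves. Let $e$ be a node of $C$. By stability, $e$ lies on a simple cycle of the dual graph that passes through the root. There is a line bundle $L$ of order two on a twisted curve over $C$ whose character is non-trivial precisely at the nodes of this cycle. We first show that there is a torsion line bundle $M$ on $C$ for which
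\[
H^0\bigl(L\otimes M((g-1)p)\bigr)=0.
\]

Let $k$ be the number of nodes that join the root to the tail met by the cycle, with $k=2$ if the cycle is a self-node of the root. On the normalisation of each component in the cycle, the direct image of $L\otimes M$ has degree $-1$. On the other components it has degree $0$. So a section vanishes on the whole tail met by the cycle, and it is determined on any other tail by its value at one point.

Let $C'$ be obtained from the normalisation of the root by gluing transversally the attaching points of each other tail, and the branches of each other self-node. It is an integral curve of arithmetic genus $g-k+1$. By the previous paragraph, the sections in question are those of a line bundle on $C'$ of degree $(g-1)-1-(k-2)=g-k$. A general line bundle of this degree on $C'$ has no sections. The homomorphism $\Pic^0(C)\to\Pic^0(C')$ is surjective, and torsion points are Zariski dense in the semi-Abelian variety $\Pic^0(C)$. This gives the required $M$.

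Let $r$ be an even multiple of the order of $M$. Let $\mathcal R$ be the smooth proper stack of $r$\textsuperscript{th} roots of the trivial bundle on twisted one-pointed curves, with universal curve $\pi$ and universal root $\mathcal L$. In degree one, Chiodo's formula~\cite[Theorem~1.1.1]{Chiodo} states that:
\[
c_1(R\pi_*\mathcal L)=\lambda-\Delta\quad\text{in $\Pic(\mathcal R)\otimes\mathbb Q$.}
\]
Here $\Delta$ is the boundary divisor in which the divisor of the smoothing parameter of a node of age $a\in[0,1)$ has coefficient $a(1-a)/2$. In particular, $\Delta$ is effective, and near the point $[L\otimes M]$, it contains the branch of the boundary on which $e$ persists.

The complex $R\pi_*\mathcal L((g-1)p)$ has rank zero. The inverse of its determinant has class $\binom g2\psi-\lambda+\Delta$, and it has a canonical section that does not vanish at $[L\otimes M]$. A power of $\lambda$ is generated by its sections, since it is pulled back from an ample bundle on the Satake compactification. We multiply a suitable power of the canonical section by a section of the same power of $\lambda$ that does not vanish at $C$. This gives a meromorphic section $s$ of $\psi^{d}$ on $\mathcal R$, for some $d>0$. It is holomorphic over $\M_{g,1}$, and near $[L\otimes M]$ its divisor is a negative multiple of $\Delta$.

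Let $z'$ be a coordinate at $p$ in a local family around $C$ such that $\{|z'|<1\}$ is a disc in each fibre. The Schwarz lemma gives $\|dz'\|\geq1$. So $\|s\|$ tends to infinity along $\Delta$ near $[L\otimes M]$. Let $f$ be the function on $U$ obtained by summing $\|s\|^2$ over all $r$\textsuperscript{th} roots. Since $\mathcal R\to\Mb_{g,1}$ is open, $f$ tends to infinity at every point near $C$ at which $e$ persists. Moreover, by~(\ref{eq:omega}), the function
\[
\frac1d\log(1+f)=\frac1d\log\Bigl(\|v\|^{2d}+\sum|s(v^{d})|^2\Bigr)-\log\|v\|^2
\]
has Levi form at least $-2\pi\omega$, because the first term on the right is plurisubharmonic.

We carry out this construction for each node of $C$. At every boundary point near $C$, at least one of these nodes persists. Hence there is a countable family $(f_j,d_j)$ such that at each boundary point of $\Mb_{g,1}$ with $h=0$, some $f_j$ tends to infinity. If the numbers $\varepsilon_j>0$ decrease rapidly enough, then
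\[
\varphi=1-\log\varepsilon_1+\log\sum_j\varepsilon_j(1+f_j)^{1/d_j}
\]
is smooth and has the stated properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} A.~Andreotti and H.~Grauert, Th\'eor\`emes de finitude pour la cohomologie des espaces complexes, \emph{Bull. Soc. Math. France} \textbf{90} (1962), 193--259.

\bibitem{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem{BBP} T.~Brendle, N.~Broaddus and A.~Putman, The high-dimensional cohomology of the moduli space of curves with level structures II: punctures and boundary, \emph{Israel J. Math.}

\bibitem{Chiodo} A.~Chiodo, Towards an enumerative geometry of the moduli space of twisted curves and $r$th roots, \emph{Compos. Math.} \textbf{144} (2008), 1461--1496.

\bibitem{Demailly} J.-P.~Demailly, Cohomology of $q$-convex spaces in top degrees, \emph{Math. Z.} \textbf{204} (1990), 283--295.

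\bibitem{Diaz} S.~Diaz, A bound on the dimensions of complete subvarieties of $\M_g$, \emph{Duke Math. J.} \textbf{51} (1984), 405--408.

\bibitem{FL} C.~Faber and E.~Looijenga, Remarks on moduli of curves, in \emph{Moduli of curves and abelian varieties}, Vieweg, 1999, 23--45.

\bibitem{FoP} C.~Fontanari and S.~Pascolutti, An affine open covering of $\M_g$ for $g\leq5$, \emph{Geom. Dedicata} \textbf{158} (2012), 61--68.

\bibitem{FuP} N.~Fullarton and A.~Putman, The high-dimensional cohomology of the moduli space of curves with level structures, \emph{J. Eur. Math. Soc.} \textbf{22} (2020), 1261--1287.

\bibitem{GGM} D.~L.~Gon\c{c}alves, J.~Guaschi and M.~Maldonado, Embeddings and the (virtual) cohomological dimension of the braid and mapping class groups of surfaces, arXiv:1610.03288.

\bibitem{GK} S.~Grushevsky and I.~Krichever, The universal Whitham hierarchy and the geometry of the moduli space of pointed Riemann surfaces, \emph{Surv. Differ. Geom.} \textbf{14} (2009), 111--129.

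\bibitem{Hain} R.~Hain, Normal functions and the geometry of moduli spaces of curves, in \emph{Handbook of moduli, Volume I}, International Press, 2013, 527--578.

\bibitem{Hamm} H.~Hamm, Zum Homotopietyp $q$-vollst\"andiger R\"aume, \emph{J. Reine Angew. Math.} \textbf{364} (1986), 1--9.

\bibitem{Harer} J.~Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, \emph{Invent. Math.} \textbf{84} (1986), 157--176.

\bibitem{Ivanov} N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. \textbf{115}, Amer. Math. Soc., 1992.

\bibitem{Ko} M.~Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function, \emph{Comm. Math. Phys.} \textbf{147} (1992), 1--23.

\bibitem{L95} E.~Looijenga, Cellular decompositions of compactified moduli spaces of pointed curves, in \emph{The moduli space of curves}, Progr. Math. \textbf{129}, Birkh\"auser, 1995, 369--400.

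\bibitem{L12} E.~Looijenga, Cohomological amplitude for constructible sheaves on moduli spaces of curves, arXiv:1203.4548.

\bibitem{Mondello} G.~Mondello, On the cohomological dimension of the moduli space of Riemann surfaces, \emph{Duke Math. J.} \textbf{166} (2017), 1463--1515.

\bibitem{Richberg} R.~Richberg, Stetige streng pseudokonvexe Funktionen, \emph{Math. Ann.} \textbf{175} (1968), 257--286.

\bibitem{RV} M.~Roth and R.~Vakil, The affine stratification number and the moduli space of curves, in \emph{Algebraic structures and moduli spaces}, CRM Proc. Lecture Notes \textbf{38}, Amer. Math. Soc., 2004, 213--227.

\bibitem{Scott} P.~Scott, Subgroups of surface groups are almost geometric, \emph{J. London Math. Soc.} \textbf{17} (1978), 555--565.

\bibitem{Wall} C.~T.~C.~Wall, Finiteness conditions for CW-complexes, \emph{Ann. of Math.} \textbf{81} (1965), 56--69.

\bibitem{W1} S.~Wolpert, Cusps and the family hyperbolic metric, \emph{Duke Math. J.} \textbf{138} (2007), 423--443.

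\bibitem{W2} S.~Wolpert, Behavior of geodesic-length functions on Teichm\"uller space, \emph{J. Differential Geom.} \textbf{79} (2008), 277--334.

\end{thebibliography}

\end{document}
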